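\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}
\newcommand{\Real}{\mathbb R}
\newcommand{\Sph}{\mathbb S}

\title[The Clifford Torus and Entropy]{The Clifford Torus and the Entropy of Self-Shrinkers of Positive Genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a closed self-shrinker of positive genus in $\Real^3$ has Colding-Minicozzi entropy greater than $\pi/2$, the normalized conformal volume of the Clifford torus. This was conjectured by Bernstein. We also show that every non-flat asymptotically conical self-shrinker in $\Real^3$ has entropy at least $\pi/2$, and we extend the first result to all dimensions. The proofs use the Allen-Cahn flow on the sphere to build a degree that distinguishes inward from outward singularities of mean curvature flow.
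\end{abstract}
\maketitle

\section{Introduction}
The \emph{entropy} \cite{CM} of an $n$-dimensional submanifold of $\Real^N$, or of a Radon measure $\mu$, is
$$
\lambda_{CM}^n[\mu]=\sup_{x\in\Real^N,\,\tau>0}F_{x,\tau}[\mu],\qquad
F_{x,\tau}[\mu]=(4\pi\tau)^{-\frac n2}\int e^{-\frac{|y-x|^2}{4\tau}}\,d\mu(y).
$$
It does not increase along mean curvature flow. Singularities of the flow are modeled on \emph{self-shrinkers}, the solutions of $\mathbf H+\frac12x^\perp=0$, so lower bounds for the entropy of self-shrinkers restrict the singularities that can form. Our self-shrinkers are smooth, connected and properly embedded. We write $\Lambda_k$ for the entropy of the round $k$-sphere, so that $\Lambda_1\approx1.520$ and $\Lambda_2\approx1.472$.

Colding-Ilmanen-Minicozzi-White \cite{CIMW} showed that the round sphere has the least entropy among closed self-shrinking hypersurfaces. Hershkovits-White \cite{HW} improved the bound to $\Lambda_k$ when the $k$-th homology is non-trivial. Bernstein-Wang \cite{BW} showed that planes, round spheres and round cylinders are the only self-shrinkers in $\Real^3$ with entropy below $\Lambda_1+\delta$. Their $\delta>0$ comes from compactness, and we know of no explicit bound beyond $\Lambda_1$ in the literature.

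Bernstein \cite{B} related entropy to the conformal volume of Li-Yau \cite{LY}. In view of the solution of the Willmore conjecture by Marques-Neves \cite{MN}, he conjectured that the Clifford torus supplies such a bound \cite[Conjecture B.3]{B}. We prove this.

\begin{thm}\label{ClosedThm}
If $\Sigma\subset\Real^3$ is a closed self-shrinker of positive genus, then $\lambda_{CM}^2[\Sigma]>\frac\pi2$.
\end{thm}

The work of Chu-Sun \cite{CS} suggests that the positive genus self-shrinker of least entropy is not compact. With an additional argument the bound extends to conical ends.

\begin{thm}\label{ACThm}
If $\Sigma\subset\Real^3$ is an asymptotically conical self-shrinker other than a plane, then $\lambda_{CM}^2[\Sigma]\geq\frac\pi2$.
\end{thm}

By \cite{Br,LWang}, the only self-shrinkers of finite topology in $\Real^3$ not accounted for are those with a cylindrical end. Ilmanen has conjectured that the round cylinder is the only one. We do not treat such ends.

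For $n\geq2$ set
$$
\Theta_n=\frac{\Lambda_{\lfloor n/2\rfloor}\Lambda_{\lceil n/2\rceil}}{\Lambda_n}.
$$
Then $\Theta_n|\Sph^n|$ is the least volume of a minimal Clifford hypersurface of $\Sph^{n+1}$. One has $\Theta_2=\frac\pi2$, $\Theta_3\approx1.540$ and $\Theta_4=\frac32$.

\begin{thm}\label{HighThm}
Let $n\geq2$ and let $\Sigma\subset\Real^{n+1}$ be a closed self-shrinker bounding the compact region $\Omega$. If $\lambda_{CM}^n[\Sigma]\leq\Theta_n$, then $\chi(\Omega)=1$.
\end{thm}

When $n=2$, $\chi(\Omega)=1-\mathrm{genus}(\Sigma)$, so this contains Theorem \ref{ClosedThm}. As $\Theta_n>\Lambda_{\lfloor n/2\rfloor}$, it improves on \cite{HW} when $\chi(\Omega)\neq1$ and the homology lies in the middle dimensions.

The constant comes from the following fact.

\begin{thm}[\cite{Alm,MN} for $m=2$, \cite{OA} for $m\geq3$]\label{GapThm}
A closed, connected, embedded minimal hypersurface of $\Sph^{m+1}$ that is not an equator has volume at least $\Theta_m|\Sph^m|$.
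\end{thm}

The case $m\geq3$ is the Solomon-Yau conjecture, and \cite{OA} is a recent preprint. It is used only for Theorem \ref{HighThm} with $n\geq3$.

\subsection{Conformal volume}
The normalized conformal volume of an $n$-dimensional submanifold $\Sigma\subset\Real^N$ is
$$
\bar\lambda_{LY}^n[\Sigma]=\sup_{x\in\Real^N,\,r>0}\frac1{|\Sph^n|}\int_\Sigma\Big(\frac{2r}{r^2+|y-x|^2}\Big)^nd\mathcal H^n(y).
$$
Its stable conformal volume \cite{B} is $\bar\lambda^\infty_{LY}[\Sigma]=\lim_{m\to\infty}\bar\lambda_{LY}^{n+2m}[\Sigma\times\Real^{2m}]$. The main theorem of \cite{B} is that $\bar\lambda_{LY}^n\leq\lambda_{CM}^n$ on self-shrinkers. We need this on other surfaces, and it turns out to hold without any hypothesis.

\begin{prop}\label{LYProp}
Every proper $n$-dimensional submanifold $\Sigma\subset\Real^N$ satisfies
$$
\bar\lambda_{LY}^n[\Sigma]\leq\bar\lambda_{LY}^\infty[\Sigma]=\lambda_{CM}^n[\Sigma].
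$$
\end{prop}

This answers the parts of \cite[Question B.1]{B} that concern conformal volume. It also shows that Theorem \ref{ClosedThm} cannot follow from genus and conformal volume alone: thin tori of revolution have entropy close to $\Lambda_1$, and hence $\bar\lambda^2_{LY}<\frac\pi2$.

\subsection{A degree for paths of sets}
We instead use a closed loop of regions. A non-round closed self-shrinker can be pushed to either side and then flowed. The singularities are convex as seen from inside in one case, and from outside in the other.

If the entropy is below $\Theta_n$, then every translate and dilate of every region in the loop has spherical perimeter below $\Theta_n|\Sph^n|$. The Allen-Cahn flow on $\Sph^{n+1}$ drives such a region toward a hemisphere, the empty set or the whole sphere. We count, with signs, the regions that end at the hemisphere centered at infinity. At large scales the count is zero. A reflection argument shows that convex sets never contribute, and so at small scales the count is $1-\chi(\Omega)$.

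The idea that genus appears as the degree of a conformally enlarged family is due to Marques-Neves \cite{MN}; see \cite{KZ} for a related use of min-max in Gaussian space. The one-sided flows come from \cite{CIMW,BW,HW,CCMS}. The distinction between inward and outward neckpinches is central in \cite{CS}. Low energy solutions of the Allen-Cahn equation on $\Sph^3$ are studied in \cite{Hie}, and the reflection argument is Alexandrov's, in the parabolic form of \cite{CG}.

\section{Conformal volume and spherical perimeter}
Let $d\nu=\Gamma(\frac n2)^{-1}\beta^{\frac n2-1}e^{-\beta}d\beta$, which is a probability measure on $(0,\infty)$.

\begin{lem}
For every Radon measure $\mu$ on $\Real^N$,
\begin{equation}\label{MixEqn}
\frac1{|\Sph^n|}\int\Big(\frac{2r}{r^2+|y-x|^2}\Big)^nd\mu(y)=\int_0^\infty F_{x,\frac{r^2}{4\beta}}[\mu]\,d\nu(\beta).
\end{equation}
\end{lem}
\begin{proof}
Insert $(1+z)^{-n}=\Gamma(n)^{-1}\int_0^\infty\beta^{n-1}e^{-\beta(1+z)}d\beta$ with $z=r^{-2}|y-x|^2$. This gives the identity up to a factor depending only on $n$. Both sides equal $1$ on an $n$-plane through $x$.
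\end{proof}

\begin{proof}[Proof of Proposition \ref{LYProp}]
By \eqref{MixEqn}, for every $m\geq0$,
$$
\bar\lambda_{LY}^{n+2m}[\Sigma\times\Real^{2m}]\leq\lambda_{CM}^{n+2m}[\Sigma\times\Real^{2m}]=\lambda_{CM}^n[\Sigma].
$$
The inequality $\lambda_{CM}^n\leq\bar\lambda_{LY}^\infty$ is part of \cite[Theorem 1.8]{B}.
\end{proof}

From now on $N=n+1$. Subsets of $\Real^{n+1}$ carry the $L^1_{loc}$ topology. We identify them with subsets of $\Sph^{n+1}$ by
$$
\mathcal S(x)=(1+|x|^2)^{-1}(2x,1-|x|^2).
$$
Let $P(E)$ be the perimeter of $\mathcal S(E)$ divided by $|\Sph^n|$. The space $\mathcal L_A=\{E:P(E)\leq A\}$ is closed. We call
$$
E_{x,r}=r^{-1}(E-x)
$$
a \emph{view} of $E$. If $\mu$ is the perimeter measure of $E$, then $P(E_{x,r})$ is the quantity \eqref{MixEqn}. In particular, it is at most $\lambda_{CM}^n[\mu]$.

A \emph{half-space} is a set $H_{c,v}=\{y:c+v\cdot y>0\}$ with $(c,v)\neq0$. This includes $\emptyset$ and $\Real^{n+1}$, both of which we regard as convex. A set $E$ is \emph{star-shaped} about $p$ if $p+s(E-p)\subset E$ for $0<s<1$.

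\section{Properties of sets of small spherical perimeter}
The goal of this section is the following.

\begin{prop}\label{GProp}
For $1<A<\Theta_n$ there is a continuous map
$$
G=(g,h):\mathcal L_A\to(\Real^{n+2}\times\Real)\setminus\{0\}
$$
with the following properties.
\begin{enumerate}
\item Suppose $g(E)=0$. If $E$ is star-shaped about some point, then $h(E)>0$. If its complement is, then $h(E)<0$. In particular, $g\neq0$ on cones with any vertex.
\item $g(H_{c,v})\neq0$ and $g(H_{c,v})\cdot(c,v)\geq0$.
\end{enumerate}
\end{prop}

We first extend Theorem \ref{GapThm} to singular boundaries. Set $\Theta_1=2$. The function
$$
\ell(p)=\log\Lambda_p=\tfrac p2\log\tfrac p{2e}+\log(2\sqrt\pi)-\log\Gamma(\tfrac{p+1}2)
$$
is convex, since $\ell''=\frac1{2p}-\frac14\sum_{j\geq0}(j+\frac{p+1}2)^{-2}>0$. Hence $\ell(p)+\ell(q)-\ell(p+q)$ decreases in each variable, and $\Theta_m$ decreases in $m$.

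\begin{lem}\label{VarLem}
Let $E\subset\Sph^{m+1}$ have finite perimeter. If the varifold $V=|\partial^*E|$ is non-zero, stationary and of mass less than $\Theta_m|\Sph^m|$, then it is an equator.
\end{lem}
\begin{proof}
By monotonicity for the cone over $V$, the density of $V$ is everywhere less than $\Theta_m\leq2$. So any tangent cone has multiplicity one almost everywhere. By Allard's theorem the blow-ups converge smoothly near almost every point of it. Hence it is the reduced boundary of the limit of the blow-ups of $E$, and that limit is a cone.

If $m=1$, the tangent cone is an even number of rays with density less than $2$, and so is a line. If $m\geq2$, it is a plane by induction applied to its link. Thus $V$ is smooth and embedded. Each component has volume at least $|\Sph^m|$, so there is only one. The claim is now clear if $m=1$, and otherwise follows from Theorem \ref{GapThm}.
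\end{proof}

Next we turn sets into phase fields without increasing the energy. Let $\Phi$ be the standard normal distribution function, $I=\Phi'\circ\Phi^{-1}$, and $T_t=e^{t\Delta}$ the heat semigroup of $\Sph^{n+1}$. As the Ricci curvature is non-negative, inequalities of Bakry-Ledoux \cite{BL} (see also \cite[\S8.5--8.6]{BGL}) give, for smooth $0\leq f\leq1$,
\begin{equation}\label{BLEqn}
I(T_tf)\leq T_t\sqrt{I(f)^2+2t|\nabla f|^2},\qquad\sqrt{2t}\,|\nabla T_tf|\leq I(T_tf).
\end{equation}
For $\epsilon>0$ and $t=\epsilon^2/4$, set
$$
u_E=\Phi\big(2^{-\frac12}\Phi^{-1}(T_t1_E)\big).
$$
The map $E\mapsto u_E$ is continuous into $C^0(\Sph^{n+1};[0,1])$.

\begin{lem}\label{PhaseLem}
For every set $E$ of finite perimeter,
$$
\int_{\Sph^{n+1}}\frac\epsilon2|\nabla u_E|^2+\frac{I(u_E)^2}{2\epsilon}\leq P(E)\,|\Sph^n|\int_0^1I.
$$
\end{lem}
\begin{proof}
Let $w=T_t1_E$. Approximate $1_E$ in $L^1$ by smooth functions whose total variations converge to the perimeter. Then \eqref{BLEqn} gives
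$$
\int I(w)\leq\sqrt{2t}\,P(E)|\Sph^n|,\qquad|\nabla\Phi^{-1}(w)|\leq(2t)^{-\frac12}.
$$
The second bound implies $\epsilon|\nabla u_E|\leq I(u_E)$. Also $I(u_E)^2=(2\pi)^{-\frac12}I(w)$. So the left side is at most
$$
\frac1{\epsilon\sqrt{2\pi}}\int I(w)\leq\frac{P(E)|\Sph^n|}{2\sqrt\pi}.
$$
Finally, $\int_0^1I=\frac1{2\sqrt\pi}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{GProp}]
Fix $A'\in(A,\Theta_n)$. Since $I(u)/u\to\infty$ as $u\to0$, there is a smooth double-well potential $W$ such that
\begin{itemize}
\item $W(1-u)=W(u)$, $W'>0$ on $(0,\frac12)$, and $W=u^2$ near $(-\infty,0]$;
\item $2W\leq I^2$ on $[0,1]$, and $\sigma:=\int_0^1\sqrt{2W}\geq\frac A{A'}\int_0^1I$.
\end{itemize}
For $u:\Sph^{n+1}\to[0,1]$ let
$$
\mathcal E_\epsilon(u)=\frac1{\sigma|\Sph^n|}\int\frac\epsilon2|\nabla u|^2+\frac{W(u)}\epsilon,\qquad
b(u)=\int(2u(z)-1)\,(1,z)\,dz\in\Real^{n+3}.
$$
By Lemma \ref{PhaseLem}, $\mathcal E_\epsilon(u_E)\leq A'$ on $\mathcal L_A$.

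\emph{Step 1.} There is a $\delta>0$ so that, for small $\epsilon$, $\mathcal E_\epsilon(u)\leq1+\delta$ implies $b(u)\neq0$.

Otherwise, Modica-Mortola compactness \cite{Mod} produces a set $E$ with $P(E)\leq1$ and $b(1_E)=0$. It has half the volume of the sphere, so by the isoperimetric theorem it is a hemisphere. But $b\neq0$ on hemispheres.

\emph{Step 2.} For small $\epsilon$, no critical point $0\leq u\leq1$ has $\mathcal E_\epsilon(u)\in[1+\delta,A']$.

Otherwise, apply the theorem of Hutchinson-Tonegawa \cite{HT} (see \cite{Gua} for closed manifolds) to a sequence with $\epsilon\to0$. A subsequence converges to some $1_E$. The energies concentrate on a stationary integral varifold $V$, of mass between $(1+\delta)|\Sph^n|$ and $A'|\Sph^n|$. Its density is odd almost everywhere on $\partial^*E$ and even almost everywhere else. The density is less than $2$, so $V=|\partial^*E|$. This contradicts Lemma \ref{VarLem}.

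\emph{Step 3.} Fix such an $\epsilon$. There is an $\eta>0$ with $\|\Delta u-\epsilon^{-2}W'(u)\|_{L^2}\geq\eta$ whenever $0\leq u\leq1$ and $\mathcal E_\epsilon(u)\in[1+\delta,A']$. Indeed, a sequence violating this is bounded in $H^2$, so it subconverges in $H^1$ to a critical point excluded by Step 2.

Let $u(t)$ solve $\partial_tu=\Delta u-\epsilon^{-2}W'(u)$ with $u(0)=u_E$. Its energy decreases at a definite rate while it exceeds $1+\delta$. So there is a time $T$, independent of $E\in\mathcal L_A$, with $\mathcal E_\epsilon(u(T))\leq1+\delta$. Define
$$
G(E)=b(u(T)).
$$
This map is continuous, and it is non-zero by Step 1. Passing to the complement replaces $u$ by $1-u$, and so $G$ by $-G$.

\emph{Step 4.} Write $G=(g_0,g_1,h)\in\Real\times\Real^{n+1}\times\Real$. For $a\in\Real^{n+2}\setminus\{0\}$ let $R_a$ be the reflection in $a^\perp$. Call $f$ \emph{$a$-polarized} if $f\geq f\circ R_a$ on $\{z\cdot a>0\}$.

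This property is preserved by composition with increasing functions. It is also preserved by the heat flow and the Allen-Cahn flow, by the maximum principle for $f-f\circ R_a$ on the hemisphere. Hence
\begin{equation}\label{PolEqn}
1_E\text{ is $a$-polarized}\implies(g_1(E),h(E))\cdot a\geq0.
\end{equation}

Let $E$ be star-shaped about $p$, and take $a=(p,1)$. Under $\mathcal S$, the hemisphere $\{z\cdot a>0\}$ is the ball $\{|x-p|^2<1+|p|^2\}$, and $R_a$ is the inversion in its boundary. This inversion moves exterior points along rays toward $p$, so $1_E$ is $a$-polarized. If $g(E)=0$, then \eqref{PolEqn} gives $h(E)\geq0$, and so $h(E)>0$. Taking complements completes the proof of (1).

A half-space and its complement are both convex, so $g(H_{c,v})\neq0$. If $v\neq0$, then $1_{H_{c,v}}$ is $(v,0)$-polarized, so $g_1\cdot v\geq0$. A reflection exchanges $H_{0,v}$ with its complement, so $g_0(H_{0,v})=0$. By the comparison principle $g_0$ is monotone under inclusion, and hence $c\,g_0(H_{c,v})\geq0$. The case $v=0$ is immediate. This proves (2).
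\end{proof}

\section{Properties of the degree}
Fix $A$ and $G$ as in Proposition \ref{GProp}. Let $\gamma:s\in[0,1]\mapsto E(s)$ be a continuous path of sets and $B$ a ball. Let $r>0$ be such that $E(s)_{x,r}\in\mathcal L_A$ for all $s$ and all $x\in\bar B$.

A \emph{zero} at scale $r$ is a pair $(s,x)$ with $g(E(s)_{x,r})=0$. It is \emph{positive} or \emph{negative} according to the sign of $h(E(s)_{x,r})$, which cannot vanish there. Suppose there are no zeros on the boundary of $[0,1]\times\bar B$. We let $N_\pm(\gamma)$ be the Brouwer degree at $0$ of
$$
(s,x)\mapsto g(E(s)_{x,r})\quad\text{on the open set}\quad\{(s,x):\pm h(E(s)_{x,r})>0\}.
$$
The orientation is fixed by Lemma \ref{EulerLem}. For a loop we use $\Sph^1\times\bar B$ instead.

These numbers add under concatenation and change sign under reversal. They are unchanged by homotopies of $\gamma$ and $r$, provided the views stay in $\mathcal L_A$ and no zeros reach the boundary.

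A \emph{blow-up} of $\gamma$ is a limit of views $E(s_i)_{x_i,r_i}$ with $x_i\in\bar B$ and $r_i\to0$. In the next two lemmas we assume that the views lie in $\mathcal L_A$ at all small scales.

\begin{lem}\label{TypeLem}
If all blow-ups of $\gamma$ are convex, then $\gamma$ has no negative zeros at small scales. If all have convex complement, it has no positive zeros at small scales. In particular, a smooth isotopy has no zeros at small scales.
\end{lem}
\begin{proof}
A sequence of negative zeros with $r_i\to0$ gives, by compactness of $\mathcal L_A$, a convex set with $g=0$ and $h\leq0$. This contradicts Proposition \ref{GProp}(1). The second claim is symmetric.
\end{proof}

\begin{lem}\label{EulerLem}
Suppose $\partial E(0)$ and $\partial E(1)$ are smooth near $\bar B$. Suppose also that, near $\partial B$, the $\partial E(s)$ are smooth, transverse to $\partial B$ and continuous in $s$ in $C^2$. Then, at small scales,
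$$
N_+(\gamma)+N_-(\gamma)=\chi(E(1)\cap\bar B)-\chi(E(0)\cap\bar B).
$$
\end{lem}
\begin{proof}
Choose $\rho(s,\cdot)$, continuous in $s$ in $C^2$, which is a defining function for $E(s)$ near $\partial B$, and near all of $\bar B$ when $s=0,1$. That is, in these regions $E(s)=\{\rho>0\}$ and $0$ is a regular value. Let $m=(\rho,r\nabla\rho)$. On the boundary of $[0,1]\times\bar B$ one has $|m|\geq cr$.

We claim that, on this boundary and for small $r$, $g(E(s)_{x,r})$ is never a non-positive multiple of $m$. Otherwise, take a sequence with $r_i\to0$ and $m_i/|m_i|\to(c,v)$. By Taylor's theorem the views converge to $H_{c,v}$. This contradicts Proposition \ref{GProp}(2).

By the straight-line homotopy, $N_++N_-$ is therefore the degree of $(\rho,\nabla\rho)$. After a small perturbation, $\rho$ is smooth and the zeros of this map are non-degenerate. Each is a non-degenerate critical point of $\rho(s,\cdot)$ whose value crosses $0$. By Morse theory it changes $\chi(\{\rho(s,\cdot)\geq0\}\cap\bar B)$ by the sign of $\partial_s\rho\cdot\det(-\nabla^2\rho)$. This is $(-1)^{n+1}$ times the sign of the Jacobian. By transversality there are no other changes. We orient $[0,1]\times\bar B$ so as to absorb the factor $(-1)^{n+1}$.
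\end{proof}

\section{Closed self-shrinkers}\label{ClosedSec}
By a \emph{flow of sets} we mean a family $E_t$ together with an integral Brakke flow $\mu_t$ of bounded entropy such that
\begin{itemize}
\item the perimeter measure of $E_t$ is at most $\mu_t$;
\item $1_{E_t}(x)$ is locally constant off the spacetime support of the flow.
\end{itemize}
We use three standard consequences of Huisken's monotonicity formula. First,
\begin{equation}\label{HuiskenEqn}
F_{x,\tau}[\mu_{t}]\leq F_{x,\tau+t-t'}[\mu_{t'}]\qquad(t'\leq t).
\end{equation}
Second, the time slices of the support have Lebesgue measure zero, so $t\mapsto E_t$ is continuous. Third, after the initial time the supports converge when the Brakke flows do. Hence flows of sets with a uniform entropy bound subconverge, at every such time, to a flow of sets.

We rely on the following result of Hershkovits-White, stated for the unnormalized flow.

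\begin{thm}[\cite{HW}]\label{HWThm}
Let $D\subset\Real^{n+1}$ be a closed region with smooth compact boundary, and let $t_0>-1$. Suppose that $\mathbf H+\frac{(x-x_0)^\perp}{2(t_0+1)}$ is non-zero and points into $D$ along $\partial D$. Let $D_t$ be the level set flow with $D_{-1}=D$. Then, for $t\in[-1,t_0)$:
\begin{enumerate}
\item $(t_0-t)^{-\frac12}(D_t-x_0)$ is decreasing in $t$.
\item $\mathcal H^n\llcorner\partial D_t$ is a Brakke flow with compact slices. It is smooth off a closed set of parabolic dimension at most $n-1$.
\item Every singular point has \emph{convex type} \cite{W13}. That is, its tangent flows are multiplicity one shrinking spheres or cylinders. Moreover, if regular points $(z_i,t_i)$ with mean curvature $H_i$ converge to it, then $H_i\to\infty$ and $H_i(D_{t_i}-z_i)$ subconverges smoothly to a convex set.
\end{enumerate}
\end{thm}

\begin{lem}\label{ConvexLem}
In Theorem \ref{HWThm}, let $t_1<t_0$. Every blow-up of the path $D_t$, $t\in[-1,t_1]$, is convex.
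\end{lem}
\begin{proof}
Consider views $(D_{t_i})_{x_i,r_i}$ with $r_i\to0$. We may assume that $(x_i,t_i)$ converges to a singular point, as otherwise the limit is a half-space. After passing to a subsequence, the flows
$$
E^i_t=r_i^{-1}(D_{t_i+r_i^2t}-x_i)
$$
converge to a flow of sets $E_t$.

Brakke's inequality bounds $\iint|\mathbf H|^2$ for these flows on compact sets, uniformly in $i$. By Fatou's lemma, for almost every $t$ there is a subsequence along which $\int_{\partial E^i_t}|\mathbf H|^2$ is locally bounded. Fix such a $t$.

If the areas of the $\partial E^i_t$ tend to zero locally, then $E_t$ is $\emptyset$ or $\Real^{n+1}$. Otherwise, along a further subsequence, $\partial E^i_t$ has a regular point in a fixed ball at which the mean curvature is bounded. At the corresponding points of the original flow, $r_iH_i$ is bounded. By Theorem \ref{HWThm}(3), $E_t$ is a translate of a dilate of a smooth convex set, or of one of its tangent half-spaces.

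Thus $E_t$ is convex for almost every $t$. By continuity, $E_0$ is convex.
\end{proof}

\begin{proof}[Proof of Theorem \ref{HighThm}]
We may assume that $\Sigma$ is not round. Let $\phi>0$ be the first eigenfunction of the stability operator $L$ of \cite{CM}. Let $\Sigma(s)=\partial\Omega(s)$ be the graph of $s\phi$ in the direction of the outward normal.

As $\Sigma$ is not round, $L\phi=\kappa\phi$ with $\kappa>1$. There is then an $s_0>0$ such that, for $0<|s|\leq s_0$,
\begin{itemize}
\item $\lambda_{CM}^n[\Sigma(s)]<\lambda_{CM}^n[\Sigma]$;
\item $\mathbf H+\frac12x^\perp$ is non-zero, and points outward if $s>0$ and inward if $s<0$.
\end{itemize}
See \cite[Theorem 0.15]{CM}, \cite[Lemma 1.2]{CIMW} and \cite{HW}.

Let $D^-=\Omega(-s_0)$ and let $D^+$ be the closure of the complement of $\Omega(s_0)$. Theorem \ref{HWThm} applies to both with center $(0,0)$. Its hypothesis is an open condition. So there are $t_1\in(-1,0)$ and $\delta>0$ such that it also applies with center $(x_0,t_1)$ for every $x_0\in B_\delta$. We follow both flows up to time $t_1$.

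\emph{Step 1: the final sets.} By Theorem \ref{HWThm}(1), $D^-_t$ lies in an arbitrarily small ball about $x_0$ as $t\uparrow t_1$. This holds for every $x_0\in B_\delta$, so $D^-_{t_1}=\emptyset$.

Let $\Omega_*=\Real^{n+1}\setminus D^+_{t_1}$. This set is bounded and open. It is non-empty by Theorem \ref{HWThm}(1) with center $(0,0)$. For $x_0\in B_\delta$, $\alpha>1$ and $t<t_1$ close to $t_1$,
$$
x_0+\alpha(D^+_t-x_0)\subset D^+_{t_1-\alpha^2(t_1-t)}.
$$
Letting $t\uparrow t_1$ shows that $\Omega_*$ is star-shaped about every point of $B_\delta$.

Hence, near any point of $\partial\Omega_*$, both $\Omega_*$ and its complement contain an open cone with that vertex. At a singular point, the time zero slice of a tangent flow has codimension at least two, so $\Omega_*$ would have density $0$ or $1$. Therefore $\partial\Omega_*$ is smooth, and $\chi(\bar\Omega_*)=1$.

\emph{Step 2: the loop.} Let $\gamma$ be the concatenation of the following paths:
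\begin{itemize}
\item[$\gamma_1$:] the sets $D^-_t$ in reverse order, from $\emptyset$ to $\Omega(-s_0)$;
\item[$\gamma_2$:] the isotopy $\Omega(s)$, $|s|\leq s_0$;
\item[$\gamma_3$:] the complements of the $D^+_t$, from $\Omega(s_0)$ to $\Omega_*$;
\item[$\gamma_4$:] the dilates $\alpha\Omega_*$, as $\alpha$ decreases from $1$ to $0$.
\end{itemize}

We claim that all views of these sets lie in $\mathcal L_A$ for some $A<\Theta_n$. On $\gamma_1$, $\gamma_3$ and $\gamma_4$ this follows from \eqref{MixEqn} and \eqref{HuiskenEqn}, since $\lambda_{CM}^n[\Sigma(\pm s_0)]<\Theta_n$.

On $\gamma_2$, the function $(s,x,r)\mapsto P(\Omega(s)_{x,r})$ is continuous. By \eqref{MixEqn} it is strictly less than $\Theta_n$, because $F_{x,\tau}[\Sigma(s)]\to0$ as $\tau\to\infty$. By \eqref{MixEqn} and dominated convergence, its upper limit is at most $1$ as $r\to0$ or $|x|+r\to\infty$. So its supremum is less than $\Theta_n$. This proves the claim, and we fix $G$ for this $A$.

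\emph{Step 3: the count.} The sets in $\gamma$ lie in a fixed ball. If $R$ is large, all views with $\max(|x|,r)=R$ are close to $\emptyset$, and so are not zeros. Take $B=B_R$. Increasing the scale from a small $r$ up to $R$ shows that $N_-(\gamma)=0$.

We now compute the same number at a small scale. By Lemmas \ref{TypeLem} and \ref{ConvexLem}, $\gamma_1$ and $\gamma_2$ have no negative zeros and $\gamma_3$ has no positive zeros. By Proposition \ref{GProp}(1), $\gamma_4$ has no negative zeros. So Lemma \ref{EulerLem} gives
$$
0=N_-(\gamma)=N_-(\gamma_3)+N_+(\gamma_3)=\chi(\bar\Omega_*)-\chi(\Omega)=1-\chi(\Omega).\qedhere
$$
\end{proof}

\section{Asymptotically conical self-shrinkers}
Now let $n=2$, and let $\Sigma=\partial\Omega$ be non-flat and asymptotically conical. Thus $R^{-1}\Omega$ converges as $R\to\infty$, smoothly away from the origin, to the cone $K$ over a smooth open set $U\subset\Sph^2$.

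Let $U$ have $j$ components and $\Sph^2\setminus U$ have $k$ components. Then $\Sigma$ has $e=j+k-1$ ends, and $\chi(\bar U)=2j-e$. For large $R$ one has $2\chi(\Omega\cap\bar B_R)=\chi(\Sigma\cap\bar B_R)+\chi(\bar U)$, and so
\begin{equation}\label{ChiEqn}
\chi(\Omega\cap\bar B_R)=2-k-\mathrm{genus}(\Sigma).
\end{equation}

The one-sided flows no longer end at sets that can be contracted to a point. We close up the loop by passing through surfaces of genus zero. These may have large entropy, but the flow removes it. We use three known results, in which all Brakke flows are integral, unit-regular and cyclic.

\begin{thm}[{Chodosh-Choi-Mantoulidis-Schulze \cite[\S9]{CCMS}}]\label{CCMSThm}
There are flows of sets $\Omega^\pm_t$, $t\leq0$, of entropy at most $\lambda_{CM}^2[\Sigma]$, with the following properties.
\begin{enumerate}
\item $(-t)^{-\frac12}\Omega_t^\pm\to\Omega$ locally smoothly as $t\to-\infty$.
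\item $(-t)^{-\frac12}\Omega_t^+$ is increasing in $t$, and $(-t)^{-\frac12}\Omega_t^-$ is decreasing.
\item All singularities are multiplicity one spheres or cylinders.
\item Both flows are smooth at $t=0$. The set $\Omega^+_0$ and the complement of $\Omega_0^-$ are star-shaped about the origin, with boundaries transverse to the radial field.
\end{enumerate}
\end{thm}

\begin{thm}[Choi-Haslhofer-Hershkovits \cite{CHH}]\label{CHHThm}
A non-empty ancient Brakke flow in $\Real^3$ of entropy at most $\Lambda_1$ is a static plane, a round sphere, a round cylinder, a bowl or an ancient oval. In particular, its slices bound convex sets.
\end{thm}

\begin{thm}[Bamler-Kleiner \cite{BK}, with \cite{Br,CHH}]\label{BKThm}
Exactly one Brakke flow starts from a given finite union of disjoint embedded spheres in $\Real^3$. Its tangent flows are multiplicity one planes, spheres and cylinders.
\end{thm}

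Suppose $\lambda_{CM}^2[\Sigma]<\frac\pi2$. Fix $A<\frac\pi2$ larger than both $\lambda_{CM}^2[\Sigma]$ and $\Lambda_1$, and fix the corresponding map $G$.

Theorem \ref{BKThm} assigns a flow of sets $E_t$ to each smooth bounded set $E$ whose boundary components are spheres. By compactness and uniqueness, it depends continuously on $E$. Its Gaussian densities are at most $\Lambda_1$. By upper semicontinuity of density and \eqref{MixEqn}, the views of a compact family of these flows lie in $\mathcal L_A$ at all small scales, however large the entropy. So $N_\pm$ are defined for such flows at small scales, with $B$ a large ball containing them.

\begin{lem}\label{SphereLem}
For such an $E$, the path $E_t$ from $E$ to $\emptyset$ has $N_-=-\beta(E)$. Here $\beta(E)$ is the number of bounded components of the complement of $E$.
\end{lem}
\begin{proof}
By Alexander's theorem, $\partial E$ is isotopic to a union of round spheres with distinct radii. Flowing the isotopy gives a homotopy of paths with no zeros at either end. So we may assume $\partial E$ has this form.

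Divide the path into pieces, each containing one extinction. If the vanishing sphere has $E$ on its inner side, the blow-ups are convex and the piece contributes $0$. Otherwise they have convex complement. The piece then contributes the change in $\chi$, which is $-1$, by Lemmas \ref{TypeLem} and \ref{EulerLem}. There are $\beta(E)$ spheres of the second kind.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ACThm}]
\emph{Step 1: a path through $\Omega$.} The sets $(1-t)^{-\frac12}\Omega^\pm_t$, $t\in[-\infty,0]$, form two paths starting at $\Omega$. Join them into a path $\gamma$ from $\Omega_0^-$ to $\Omega_0^+$. All of its views lie in $\mathcal L_A$.

The blow-down of each flow on $t<0$ is $\sqrt{-t}\,\Sigma$, which is smooth up to $t=0$ away from the origin. So, by White's regularity theorem \cite{W05}, the sets $E$ of $\gamma$ satisfy
\begin{equation}\label{ConeEqn}
R^{-1}E\to K\text{ as }R\to\infty,\text{ uniformly in $E$ and smoothly away from }0.
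\end{equation}

A limit flow at a singular point has entropy at most $\Lambda_1$, so Theorem \ref{CHHThm} applies to it. By Theorem \ref{CCMSThm}(2), its sets decrease in time for $\Omega^-_t$ and increase for $\Omega^+_t$. Hence the blow-ups of the first half of $\gamma$ are convex, and those of the second half have convex complement. Take $B=B_R$ with $R$ large. Lemmas \ref{TypeLem} and \ref{EulerLem} and \eqref{ChiEqn} give, at small scales,
\begin{equation}\label{FirstEqn}
N_-(\gamma)=1-\chi(\Omega\cap\bar B_R)=\mathrm{genus}(\Sigma)+k-1.
\end{equation}

\emph{Step 2: a return path of genus zero.} The surfaces $\partial\Omega_0^\pm$ are radial graphs, so their components are planar and non-compact. The complement of $\Omega_0^-$ is connected. The complement of $\Omega_0^+$ has $k$ components, since $\Omega_0^+$ is star-shaped and contains $K$ and a neighborhood of the origin.

Isotope both sets so that they agree with $K$ outside a ball. By the loop theorem, finitely many compressions turn each boundary, inside the ball, into a union of disjoint disks. Two systems of disjoint disks in a ball with the same boundary are isotopic. We realize each compression by an isotopy that collapses a tube onto an arc, with bounded area ratios.

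This gives a path $E(s)$ from $E(0)=\Omega_0^+$ to $E(1)=\Omega_0^-$ which satisfies \eqref{ConeEqn}. Its boundaries are smooth and planar, have bounded entropy, and are continuous as measures. They vary smoothly except at finitely many $s$, where the convergence is smooth away from an arc.

Next we close up these sets far away. Choose a bounded set $\hat K$, smooth away from $0$, which equals $K$ in $B_3$ and whose boundary outside $B_3$ consists of disjoint disks. For large $L$, let $\hat E(s)$ equal $E(s)$ in $B_L$ and $L\hat K$ outside $B_{2L}$. In between, cut off the graph of $\partial E(s)$ over $\partial K$. The boundaries $\partial\hat E(s)$ are unions of spheres, with entropy bounded independently of $s$ and $L$. Closing up does not change the number of components of the complement, so
$$
\beta(\hat E(0))=k-1,\qquad\beta(\hat E(1))=0.
$$

For $t>0$, the flows $\hat E(s)_t$ are continuous in $(s,t)$, including where a tube collapses. Indeed, a limit of these flows attains the limiting initial surface away from the arc, by pseudolocality \cite{INS}. By the entropy bound it has arbitrarily small mass near the arc. So Theorem \ref{BKThm} identifies it. In particular, for $t$ bounded away from $0$, the views of this family lie in $\mathcal L_A$ at small scales.

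For $T>0$, let $\gamma'$ be the path
$$
\hat E(0)\longrightarrow\hat E(0)_T\longrightarrow\hat E(1)_T\longrightarrow\hat E(1).
$$
Its middle part is $s\mapsto\hat E(s)_T$, and its other two parts follow the flows. Increasing $T$ until all the flows are extinct is a homotopy of paths. So Lemma \ref{SphereLem} gives, at small scales and counting all zeros in $\Real^3$,
\begin{equation}\label{SecondEqn}
N_-(\gamma')=-\beta(\hat E(0))+\beta(\hat E(1))=1-k.
\end{equation}

\emph{Step 3: choice of constants.} We choose $T$, then $R$, then $L\geq R^2$. Fix $A_0$ with $\lambda_{CM}^2[\Sigma]<A_0<A$. By lower semicontinuity, $\lambda^2_{CM}[\partial K]\leq\lambda_{CM}^2[\Sigma]$. So, by \eqref{ConeEqn} and the entropy bound, there is a $T$ with
$$
F_{x,\tau}[\part E(s)]\leq A_0\quad\text{for all $x$, all $s$ and all }\tau\geq T.
$$
For $s=0,1$ this holds for all $\tau>0$.

Let $Q=\{(x,r):|x|\leq R,\ 0<r\leq R\}$. We claim that, for $L$ large depending on $R$, all views of $\gamma'$ from $Q$ lie in $\mathcal L_A$. In \eqref{MixEqn}, the scales $\tau$ above a large $\tau_1=\tau_1(R)$ have small total weight, and the entropy is bounded independently of $L$. For $\tau\leq\tau_1$, \eqref{HuiskenEqn} gives
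$$
F_{x,\tau}[\partial\hat E(s)_t]\leq F_{x,\tau+t}[\partial E(s)]+o(1)\leq A_0+o(1)\quad\text{as }L\to\infty,
$$
whenever $t=T$, or $s\in\{0,1\}$ and $t\leq T$. This proves the claim.

Now let $R\gg\sqrt T$. By pseudolocality, the sets of $\gamma'$ are smooth outside $B_{R/2}$. So at small scales all zeros lie in $B_R$, and \eqref{SecondEqn} holds with $B=B_R$. Moreover, after dilation by $R^{-1}$, these sets converge to $K$ as $R\to\infty$, smoothly away from the origin.

Consider views of $\gamma$ or $\gamma'$ with $\max(|x|,r)=R$. As $R\to\infty$, they subconverge to half-spaces or to translates of $K$. By Proposition \ref{GProp}, none of them is a zero once $R$ is large.

\emph{Step 4: the count.} Letting $L$ increase to $\infty$ joins $\hat E(0)$ to $\Omega_0^+$ and $\hat E(1)$ to $\Omega_0^-$. The estimates of Step 3 hold along these two paths. They are constant near $\bar B_R$, so they have no zeros there at small scales.

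Together with $\gamma$ and $\gamma'$ they form a loop. All of its views from $Q$ lie in $\mathcal L_A$, and it has no zeros with $\max(|x|,r)=R$. Increasing the scale up to $R$ shows that its $N_-$ is zero. By \eqref{FirstEqn} and \eqref{SecondEqn},
$$
0=N_-(\gamma)+N_-(\gamma')=\mathrm{genus}(\Sigma).
$$
By Brendle's theorem \cite{Br}, an asymptotically conical self-shrinker of genus zero is a plane. This is a contradiction.
\end{proof}

\appendix
\section{Further Questions}
We do not expect $\frac\pi2$ to be optimal, as \eqref{MixEqn} averages over a wide range of scales. For comparison, the Angenent torus has entropy about $1.85$ \cite{BeK}.

\begin{ques}
Does the bound $\frac\pi2$ hold for every self-shrinker in $\Real^3$ with a cylindrical end, other than the cylinder?
\end{ques}
Such an end may produce zeros at arbitrarily large distance, so the loops above would have to be modified.

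\begin{ques}
Is every closed self-shrinker in $\Real^{n+1}$ of entropy at most $\Theta_n$ round?
\end{ques}
When $n=2$ this is true by Theorem \ref{ClosedThm} and \cite{Br}. In higher dimensions our degree detects only the Euler characteristic.

Finally, our argument uses the two sides of a hypersurface. It does not address the conjecture of Colding-Minicozzi \cite{CM2} that the round sphere minimizes entropy among closed self-shrinkers of any codimension. For surfaces, that conjecture has been proved for projective planes \cite{B} and for spheres \cite{SWang}.

\end{document}
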